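\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[1]

\title[The character correspondence]{The character correspondence\\ beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\g{\mathfrak g}\def\kk{\mathfrak k}\def\s{\mathfrak s}\def\n{\mathfrak n}
\def\p{\mathfrak p}\def\z{\mathfrak z}\def\aa{\mathfrak a}\def\h{\mathfrak h}
\def\R{\mathbb R}\def\C{\mathbb C}\def\D{\mathbb D}
\def\G{\mathrm G}\def\K{\mathrm K}\def\M{\mathrm M}\def\N{\mathrm N}
\def\Pg{\mathrm P}\def\Hg{\mathrm H}\def\T{\mathrm T}\def\A{\mathrm A}
\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\Og{\mathrm O}\def\Ug{\mathrm U}
\def\V{\mathsf V}\def\W{\mathsf W}\def\X{\mathsf X}\def\U{\mathsf U}\def\E{\mathsf E}
\def\F{\mathcal F}\def\Ss{\mathcal S}\def\Pc{\mathcal P}\def\Gc{\mathcal G}
\def\t{\tilde}\def\wt{\widetilde}\def\hot{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}
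\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{\textsf{Theorem}}
\newtheorem{pro}[thm]{\textsf{Proposition}}
\newtheorem{lem}[thm]{\textsf{Lemma}}

\begin{document}

\begin{abstract}
For every real dual pair of type I and every admissible representation we compute the character of the Euler--Poincar\'e characteristic of the theta lift and identify it with the Cauchy Harish-Chandra integral. It follows that Przebinda's conjecture on the character of the big theta lift holds, without unitarity, in a range larger than the stable range, and that it is false in general.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction.}

Let $(\G,\G')$ be a real reductive dual pair and let $\omega$ be the Weil representation. Howe \cite{Howe} proved that the largest quotient of $\omega$ which is isotypic for an irreducible admissible representation $\Pi'$ of $\wt\G'$ has the form $\Pi_{(0)}\otimes\Pi'$. The representation $\Pi_{(0)}$ of $\wt\G$, called the big theta lift, has finite length and, unless it is zero, a unique irreducible quotient $\Pi$. The theorem does not say what these representations are, and one would like a formula for their characters.

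Daszkiewicz and Przebinda \cite{DP} found one for split forms deep in the stable range. Przebinda \cite[Definition 2.17]{P1} then attached to the character $\Theta_{\Pi'}$ an invariant distribution $\Theta'_{\Pi'}$, the Cauchy Harish-Chandra integral. Let $\G_1$ be the special orthogonal group if $\G$ is an even orthogonal group, and let $\G_1=\G$ otherwise. Under the assumptions
\begin{equation}\label{hyp}
\rank\G'\le\rank\G,\qquad \Theta_{\Pi'}=0\ \text{ outside }\wt\G'_1,
\end{equation}
he conjectured that if $\Pi'$ occurs in the correspondence, then $\Theta'_{\Pi'}$ is, up to a constant, the restriction of $\Theta_{\Pi_{(0)}}$ to $\wt\G_1$; see \cite[Conjecture 1.1]{Merino}. Bernon and Przebinda \cite{BP} showed that $\Theta'_{\Pi'}$ is an invariant eigendistribution. The conjecture is known for compact $\G'$, for unitary $\Pi'$ in the stable range \cite[Theorem 1]{P2}, and for the discrete series of unitary groups of equal rank \cite{Merino}. The $p$-adic stable range is treated in \cite{LP}.

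The distribution $\Theta'_{\Pi'}$ is additive in $\Theta_{\Pi'}$, whereas the big theta lift comes from a functor which is only right exact. This suggests looking at the derived functors. Let $\F$ be the Fock model of $\omega$, let $\Pi'^c$ be the Harish-Chandra module contragredient to $\Pi'$, and put
\[
\Pi_{(i)}=H_i(\g',\K';\F\otimes\Pi'^c)\qquad(i\ge0).
\]
The study of the alternating sum of such modules was begun, over $p$-adic fields, by Adams, Prasad and Savin \cite{APS}. Over $\R$ the $\Pi_{(i)}$ have finite length by Kitagawa \cite{Kitagawa}. Geng and Xue \cite{GX} proved the same for their smooth analogues and studied the alternating sum for parabolically induced representations.

In section \ref{chc} we recall the definition of $\Theta'_{\Pi'}$ and extend it, on an open subset $\wt\G''\subseteq\wt\G$ of full measure, to all ranks and to all connected components of both groups. Our main result is the following.

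\begin{thm}\label{main}
Let $(\G,\G')$ be any real irreducible dual pair of type I and let $\Pi'$ be any genuine irreducible admissible representation of $\wt\G'$. Then
\begin{equation}\label{maineq}
\Theta'_{\Pi'}=\sum_{i\ge0}(-1)^i\,\Theta_{\Pi_{(i)}}
\end{equation}
on $\wt\G''$. If \eqref{hyp} holds, then \eqref{maineq} is an equality of distributions on $\wt\G_1$.
\end{thm}

A character is a locally integrable function, so the first assertion already determines the right hand side on all of $\wt\G$. We prove that both sides are equal to the explicit function \eqref{Lambda}. At elliptic elements this comes from commutative algebra. The other elements are reached by Osborne's character formula, together with a version of Kudla's filtration \cite{Kudla} which appears in the Fock model after a Mellin transform.

Theorem \ref{main} decides the conjecture. Let $\V$ and $\V'$ be the defining modules of $\G$ and $\G'$. Recall that the stable range means that the Witt index of $\V$ is at least $\dim\V'$.

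\begin{thm}\label{conj}
{\rm(a)} Suppose the Witt index of $\V$ is at least $\dim\V'-1$. If $\G$ is $\Og^*_{2n}$ or $\Og_n(\C)$, suppose also that $\dim\V\ge2\dim\V'-1$. Then $\Pi_{(i)}=0$ for all $i>0$ and all $\Pi'$. Hence $\Theta'_{\Pi'}=\Theta_{\Pi_{(0)}}$ on $\wt\G''$, and on $\wt\G_1$ if \eqref{hyp} holds.

{\rm(b)} For the pair $(\Ug_{2,1},\Ug_{2,1})$, where the Witt index is $\dim\V'-2$, there is a one-dimensional unitary representation $\Pi'$ such that $\Pi_{(0)}\ne0$ and $\Theta'_{\Pi'}$ is not a multiple of the character of any representation.
\end{thm}

For unitary $\Pi'$ in the stable range, Loke and Ma \cite[Theorem A]{LM} proved that $\Pi_{(0)}=\Pi$, except when $(\G,\G')=(\Og_{2n,2n},\Sp_{2n}(\R))$ and $\dim\Pi'=1$. Thus (a) contains \cite[Theorem 1]{P2}. It also settles the case left open there, in which $\G'\ne\G'_1$ and $\Pi'$ stays irreducible on $\wt\G'_1$. In the case excluded by Loke and Ma, $\Pi_{(0)}$ is reducible, so there one must read $\Pi_{(0)}$ for $\Pi$ in \cite[Theorem 1]{P2}.

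The conjecture is usually stated for the big theta lift formed from the smooth vectors $\omega^\infty$. Our last theorem shows that this makes no difference. For irreducible quotients and non-quaternionic pairs such a comparison is due to Bao and Sun \cite{BS}.

\begin{thm}\label{smooth}
Let $(\G,\G')$ be of type I and let $Y$ be a genuine Harish-Chandra module of $\wt\G'$, with Casselman--Wallach globalization $Y^\infty$. Then for every $i$ the natural map identifies $H_i(\g',\K';\F\otimes Y)$ with the sum of the $\wt\K$-isotypic components of $H_i(\g',\K';\omega^\infty\hot Y^\infty)$. In particular $\Pi_{(0)}$ is the Harish-Chandra module of the smooth big theta lift.
\end{thm}

One result that we use is a recent preprint, namely Huang's twisted Osborne formula \cite{Huang}. It enters only at elements of determinant $-1$ in an even orthogonal group. It is not needed for the assertions made under \eqref{hyp}, nor for Theorems \ref{conj}(b) and \ref{smooth}.

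\section{\bf The Weil representation.}

The modules $\V$ and $\V'$ are vector spaces over $\D=\R$, $\C$ or $\mathbb H$. One is hermitian and the other skew-hermitian for a possibly trivial involution, and either may be zero. The pair acts on $\W=\Hom_\D(\V,\V')$ by $w\mapsto g'wg^{-1}$. A tilde denotes the pullback of the metaplectic cover. Fix a positive complex structure $J$ on $\W$ which induces Cartan decompositions $\g=\kk\oplus\s$ and $\g'=\kk'\oplus\s'$, and let $\K$, $\K'$ be the corresponding maximal compact subgroups. Compact groups have Haar measure of mass one. Lie algebras are complexified in algebraic statements, and Harish-Chandra modules have finite length.

The Fock model $\F$ is the space $\C[\W]$ of holomorphic polynomials. The group $\wt\Ug(\W)$ acts on it by substitutions twisted by a genuine character $\varsigma$. Let $\mathsf d$ be the degree operator. For $0<q<1$ put
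\begin{equation}\label{thetaq}
\Theta_q(\t u)=\tr\big(q^{\mathsf d}\omega(\t u)\big)=\frac{\varsigma(\t u)}{\det_\C(1-qu^{-1})}\qquad(u\in\Ug(\W)).
\end{equation}
Elements of $\s$ and $\s'$ raise the degree by at most two, and their leading terms are multiplications by quadratic polynomials. By classical invariant theory, \cite[section 3]{Howe}, the resulting homomorphisms
\begin{equation}\label{fft}
\mu:S(\s)\to\C[\W]^{\K'},\qquad \mu':S(\s')\to\C[\W]^{\K}
\end{equation}
are surjective.

Suppose $\W=\U\oplus\W_0\oplus\U^*$, where $\U$ and $\U^*$ are dual isotropic subspaces orthogonal to $\W_0$. In the mixed model $\omega^\infty=\Ss(\U,\omega_0^\infty)$ we have, by \cite[section 3]{P2},
\begin{equation}\label{mixed}
\omega(\t m\t m_0)v(x)=\epsilon(\t m)\,|\det m_\U|^{-1/2}\,\omega_0(\t m_0)v(m^{-1}x)
\end{equation}
for $m\in\GL(\U)$ and $m_0\in\Sp(\W_0)$. Here $\epsilon$ is a genuine character whose square is the sign of the determinant. Determinants are taken over $\R$ unless indicated otherwise. For semisimple $m$, with the space of fixed vectors $\U^m$, set
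\begin{equation}\label{flat}
\Theta^\flat(\t m)=\frac{\epsilon(\t m)\,|\det m_\U|^{-1/2}}{|\det(1-m^{-1})_{\U/\U^m}|}
=\frac{\epsilon(\t m)}{|\det(1-m)_{(1-m)(\U\oplus\U^*)}|^{1/2}} .
\end{equation}
If $\U^m=0$, this is the value of the character of the Weil representation of $\U\oplus\U^*$. The function $\Theta^\flat$ is multiplicative in direct sums. A partial Fourier transform shows that it does not change when an $m$-stable summand of $\U$ is exchanged with its dual.

For a genuine Harish-Chandra module $Y$ of $\wt\G'$ we write
\[
L_i(Y)=H_i(\g',\K';\F\otimes Y),\qquad L(Y)=\sum_i(-1)^iL_i(Y).
\]

\section{\bf Characters and generic elements.}

Let $D(g)=\det(1-\Ad g)_{\g/\g^g}$ for a regular $g\in\G$, and let $D'$ be the same function for $\G'$. We use two facts about a Harish-Chandra module $Z$ of $\wt\G$.

First, $\Theta_Z$ is a locally integrable function, analytic on the regular set, and $|D|^{1/2}\Theta_Z$ is locally bounded. See \cite{HC}, and \cite{Bouaziz} for disconnected groups.

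Second, let $\Pg=\M\N$ be the stabilizer of an isotropic flag. Then the $H_p(\n,Z)$ are Harish-Chandra modules of $\wt\M$. Put $r_\n Z=\sum_p(-1)^pH_p(\n,Z)$. If $m\in\M$ is regular in $\G$ and all eigenvalues of $\Ad m$ on $\n$ have modulus less than one, then Osborne's formula holds:
\begin{equation}\label{osborne}
\det(1-\Ad m)_\n\;\Theta_Z(\t m)=\Theta_{r_\n Z}(\t m).
\end{equation}
This is \cite[Theorem 3.6]{HS} for $m\in\G_1$. For $m\notin\G_1$ it is \cite[Theorem 1.1]{Huang}; a twist by a genuine character removes the cover in that case. If $\Theta_Z$ vanishes outside $\wt\G_1$, then $Z$ and $Z\otimes\det$ have the same class, and both sides of \eqref{osborne} are zero for $m\notin\G_1$.

By the eigenvalues of $g\in\G$ we mean those on $\V\otimes_\R\C$ if $\D=\R$, and those on the complex vector space $\V$ otherwise. If they are simple, then
\[
\V=\V_e\oplus\bigoplus_{i\in I}(\E_i\oplus\E_i^*),
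\]
where the eigenvalues on $\V_e$ have modulus one, and $\E_i$ is a minimal $g$-stable subspace on which they have modulus $r_i<1$. The space $\E_i$ is an isotropic line or, only when $\D=\R$, an isotropic plane. We call $g$ \emph{generic} if in addition the $r_i$ are distinct and $g_e=g|_{\V_e}$ has a compact centralizer $\T$ in the isometry group of $\V_e$. The generic elements form an open subset $\G''$ of full measure.

The centralizer of a generic $g$ is $\Hg=\T\times\prod_iF_i^\times$, where $F_i=\R$ or $\C$ is the commutant of $g$ on $\E_i$. The group $\T$ is a product of circles and of at most two copies of $\Og_1$. We give the set $[\G'']$ of generic conjugacy classes the measure
\[
\int_{[\G'']}f(h)\,dh=\sum_{\Hg}\frac1{|W(\Hg)|}\int_{\Hg\cap\G''}f(h)\,dh ,
\]
where $\Hg$ runs over these centralizers up to conjugacy and $W(\Hg)=N_\G(\Hg)/\Hg$. Locally $[\G'']$ is identified with $\Hg$, and this measure with the Haar measure.

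A generic element is \emph{elliptic} if $I=\emptyset$. Let $\Ell(\G)$ be the set of elliptic classes. On each component of $\K$, either $\det(1-\Ad k)_\s$ vanishes identically or almost every element is elliptic. Indeed, a multiple eigenvalue of a general element of a component can only be $\pm1$, shared by the two factors of $\Og_p\times\Og_q$, and it produces a fixed vector in $\s$. Hence the Weyl integration formula for $\K$ gives, for class functions $f$,
\begin{equation}\label{weyl}
\int_\K f(k)\det(1-\Ad k)_\s\,dk=\int_{\Ell(\G)}f(t)\,|D(t)|\,dt .
\end{equation}

\begin{lem}\label{e}
The sum $e(Z)=\sum_j(-1)^j\bigwedge^j\s\otimes Z$ is a finite dimensional virtual representation of $\wt\K$. Its character equals $\det(1-\Ad k)_\s\,\Theta_Z(\t k)$ at elliptic $k$, and vanishes on the components which contain no elliptic elements.
\end{lem}

\begin{proof}
Choose a good filtration of $Z$. By Hilbert's syzygy theorem
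\begin{equation}\label{pZ}
p_Z(q,\t k)=\det(1-q^2\Ad k)_\s\sum_jq^{2j}\tr(\t k\mid\gr_jZ)
\end{equation}
is a polynomial in $q$. Since $Z$ is admissible, its value at $q=1$ is the character of $e(Z)$. That character is also the product of $\det(1-\Ad k)_\s$ and the $\wt\K$-character of $Z$, which is a distribution on $\wt\K$. This gives the vanishing.

Let $f\in C^\infty(\wt\K)$ be supported in the elliptic set and let $\varphi\in C_c^\infty(\wt\G)$ have integral one. The map $(x,k)\mapsto xkx^{-1}$ is a submersion at elliptic $k$, so it pushes $\varphi\otimes f$ forward to a test function $\Psi$. By the invariance of the trace, $\tr Z(f)=\Theta_Z(\Psi)=\int_{\wt\K}f\,\Theta_Z$. Thus the $\wt\K$-character agrees with $\Theta_Z$ on the elliptic set.
\end{proof}

Now we describe the function which will turn out to be the character of $L(Y)$. Let $g\in\G''$. Consider the subsets $S\subseteq I$ for which $\E_S=\bigoplus_{i\in S}\E_i$ is isomorphic to an isotropic subspace $\E'_S\subseteq\V'$. Write $\V'=\E'_S\oplus\V'_S\oplus\E'^*_S$ and let $\G'_S$ be the isometry group of $\V'_S$. Let $g_S\in\GL(\E'_S)\subseteq\G'$ correspond to $g|_{\E_S}$. For an elliptic $t\in\G'_S$ the element $h=g_St$ is generic in $\G'$. The product $\gamma=gh$ preserves the decomposition $\W=\U\oplus\W_c\oplus\U^*$, where
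\[
\W_c=\Hom(\V_e,\V'_S),\qquad \U=\Hom(\E_I,\V')\oplus\Hom(\V_e,\E'_S).
\]
Write $\t\gamma=\t\gamma_\U\t\gamma_c$ accordingly and put $\Theta_q^\flat(\t\gamma)=\Theta^\flat(\t\gamma_\U)\Theta_q(\t\gamma_c)$. On $\W_c$ we use the complex structure determined by the maximal compact subgroups containing $g_e$ and $t$. Define
\begin{equation}\label{Lambda}
\Lambda_Y(\t g)=\sum_S\ \lim_{q\uparrow1}\int_{\Ell(\G'_S)}\Theta_q^\flat(\t g\t h)\,\Theta_Y(\t h)\,|D'(h)|\,dt\qquad(h=g_St).
\end{equation}
The integrand does not depend on the lift $\t h$. The limits exist by parts (a) and (b) of the next lemma. In it $\T'$ is the centralizer of an elliptic element of $\G'_S$, and $\T'_\circ$ is the union of those components of $\T'$ which contain generic elements.

\begin{lem}\label{cauchy}
{\rm(a)} The function $\t t\mapsto\Theta_Y(\t h)|D'(h)|$ extends smoothly to $\wt\T'_\circ$.

{\rm(b)} As $q\uparrow1$, the functions $\t t\mapsto\Theta_q(\t g_e\t t)$ converge as distributions on $\wt\T'_\circ$, locally uniformly in the generic element $g_e\in\T$.

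{\rm(c)} If $\psi\in C^\infty(\wt\T)$ is supported in the generic set, then
\[
\Big|\int_{\wt\T}\psi(\t g_e)\,\Theta_q(\t g_e\t t)\,d\t g_e\Big|\le C(\psi)\,|D'_S(t)|^{-1/2}
\]
for all $q$ and all generic $t\in\T'$. Here $C$ is a continuous seminorm and $D'_S$ is the function $D$ of $\G'_S$.
\end{lem}

\begin{proof}
Apply \eqref{osborne} to the flag in $\E'_S$ ordered by increasing $r_i$. It expresses $\Theta_Y(\t h)|D'(h)|$ as a finite combination, with smooth coefficients, of functions $\Theta_Z(\t t)|D'_S(t)|$. These are smooth by Lemma \ref{e}. This proves (a).

In (b) and (c) we may assume $\W_c\ne0$. This excludes the complex groups, since a nontrivial complex symplectic group has no elliptic elements. We work near a point $(g_e,t)$ with $g_e$ generic and $t\in\T'_\circ$. If $\T'$ has a factor $\Og_1$, then $\G$ is symplectic and $g_e$ has no eigenvalue $\pm1$, so this factor causes no singularity in \eqref{thetaq}. Since the eigenvalues of $g_e$ are simple, each circle factor $b$ of $\T'$ contributes at most one vanishing factor to the denominator of \eqref{thetaq} at $q=1$. Hence, with $q=e^{-\varepsilon}$,
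\[
\Theta_q(\t g_e\t t)=\beta\prod_{b\in B}\frac1{\theta_{j(b)}-\zeta_b},\qquad \zeta_b=\phi_b\pm i\varepsilon .
\]
Here $B$ is a set of circle factors of $\T'$, $e^{i\phi_b}$ is an eigenvalue of $t$ belonging to $b$, $e^{i\theta_j}$ is an eigenvalue of $g_e$ belonging to the factor $j$ of $\T$, and $\beta$ is smooth up to $\varepsilon=0$. The $\phi_b$ are independent variables, so (b) follows.

For (c), suppose first that the factor $j$ is a circle. We use the partial fractions
\[
\prod_{j(b)=j}\frac1{\theta_j-\zeta_b}=\sum_{j(b)=j}\frac1{\theta_j-\zeta_b}\prod_{j(c)=j,\ c\ne b}\frac1{\zeta_b-\zeta_c}.
\]
The distributions $(\theta_j-\zeta_b)^{-1}$, in the independent variables $\theta_j$, form a bounded family. Moreover $|\zeta_b-\zeta_c|\ge|\phi_b-\phi_c|$, and $e^{\pm i(\phi_b-\phi_c)}$ are eigenvalues of $\Ad t$. If the factor $j$ is $\Og_1$, then $\G'$ is symplectic, $|\theta_j-\zeta_b|\ge\frac12|1-e^{2i\phi_b}|$, and $e^{\pm2i\phi_b}$ are eigenvalues of $\Ad t$. In each resulting term a pair of roots is used at most once, which gives (c).
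\end{proof}

\section{\bf The character on the elliptic set.}

The filtration used in this section is the one by which associated varieties of theta lifts are studied in \cite{LM}.

\begin{pro}\label{elliptic}
The $L_i(Y)$ are Harish-Chandra modules, and $\Theta_{L(Y)}(\t k)=\Lambda_Y(\t k)$ for every elliptic $k\in\K$.
\end{pro}

\begin{proof}
Filter the complex $(\bigwedge^\bullet\s'\otimes\F\otimes Y)^{\K'}$ using the degree on $\F$, giving $\s'$ the degree $2$, and giving the $j$-th step of a good filtration of $Y$ the degree $2j$. The associated graded complex is the $\K'$-invariant part of the Koszul complex of the operators $\mu'(\xi)\otimes1+1\otimes\xi$, $\xi\in\s'$, on $\C[\W]\otimes\varsigma\otimes\gr Y$. Let $\mathcal T_i$ be the homology of this invariant part.

On the Koszul homology $1\otimes\xi$ acts as $-\mu'(\xi)\otimes1$, so that homology is finitely generated over $\C[\W]$. By \eqref{fft}, $\mathcal T_i$ is finitely generated over $S(\s)$, and each of its $\wt\K$-isotypic components is finitely generated over $\C[\W]^{\K\times\K'}=\mu'(S(\s')^{\K'})$. The augmentation ideal of $S(\s')^{\K'}$ acts nilpotently on $\gr Y$, because $Y$ is admissible and finitely generated. Therefore $\mathcal T_i$ has finite $\wt\K$-multiplicities.

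The spectral sequence of the filtration shows that $\gr L_i(Y)$ is a subquotient of $\mathcal T_i$. Thus $L_i(Y)$ is admissible and finitely generated, and hence of finite length. It also shows that $L(Y)$ and $\sum_i(-1)^i\mathcal T_i$ have the same $\wt\K$-multiplicities.

The graded character of $\sum_i(-1)^i\mathcal T_i$ is
\[
R(q,\t k)=\int_{\K'}\Theta_q(\t k\t k')\,p_Y(q,\t k')\,dk'.
\]
As in \eqref{pZ}, $\det(1-q^2\Ad k)_\s\,R(q,\t k)$ is a polynomial in $q$, whose value at $q=1$ is the character of $e(L(Y))$. By Lemma \ref{e}, $R(q,\t k)\to\Theta_{L(Y)}(\t k)$ as $q\uparrow1$.

For a genuine finite dimensional representation $\tau$ of $\wt\K'$, the integral $\int_{\K'}\Theta_q(\t k\t k')\tr\tau(\t k')\,dk'$ is the graded character of the finitely generated $S(\s)$-module $(\C[\W]\otimes\varsigma\otimes\tau)^{\K'}$. Hence it too is regular at $q=1$. So we may replace $p_Y(q,\cdot)$ by $p_Y(1,\cdot)=e(Y)$ without changing the limit. Lemma \ref{e} and \eqref{weyl} turn the result into $\Lambda_Y(\t k)$.
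\end{proof}

\section{\bf A mixed model and the $\n$-homology of the lift.}\label{nhom}

Let $\V=\E\oplus\V_0\oplus\E^*$, where $\E$ is an isotropic line and the decomposition is compatible with $\K$. Let $\Pg=\M\N$ be the stabilizer of $\E$. Then $\M=\GL(\E)\times\G_0$ and $\GL(\E)=\A\times\K_\E$, with $\A=\R_{>0}$ and $\K_\E$ compact. Put $\X=\Hom(\E,\V')$ and $\W_0=\Hom(\V_0,\V')$. For a suitable $\K_\E\times\K'$-invariant norm on $\X$,
\[
\F=\Gc\otimes\F_0,\qquad \Gc=\{p(x)e^{-|x|^2}:\ p\text{ a polynomial on the real space }\X\}.
\]
The Lie algebra $\n$ has a central ideal $\z$ with $\n/\z=\Hom(\V_0,\E)$, and it acts pointwise in $x\in\X$. The ideal $\z$ acts by multiplication by the real components of $x^*x$. An element $n\in\Hom(\V_0,\E)$ acts at the point $x$ as the vector $xn\in\W_0$ of the Heisenberg algebra acts on $\F_0$. Let $\Pc_k$ be the space of homogeneous polynomials of degree $k$ on $\X$, with the action \eqref{mixed} of $\wt\GL(\X)$. We set $\Pc_\nu=0$ if $\nu$ is not a non-negative integer.

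If $\V'$ is isotropic, choose likewise $\V'=\E'\oplus\V'_0\oplus\E'^*$ and $\Pg'=\M'\N'$, and an isomorphism $x_0:\E\to\E'$ of norm one. For $a\in\GL(\E)$ put $a'=x_0ax_0^{-1}$. Then $\W=\U_0\oplus\W_{00}\oplus\U_0^*$, where
\[
\U_0=\X\oplus\Hom(\V_0,\E'^*),\qquad \W_{00}=\Hom(\V_0,\V'_0).
\]
Let $\eta=\epsilon\,|\det_{\U_0}|^{-1/2}$, a character of $\wt\M\times\wt\M'$, and let $\delta'=|\det\Ad_{\n'}|$.

Denote by $L^0$ and $L^{00}$ the maps $L$ for the pairs $(\G_0,\G')$ and $(\G_0,\G'_0)$. The covers attached to these pairs may differ from the restrictions of $\wt\G$ and $\wt\G'$. The difference is absorbed by the factors $\epsilon$ in $\Pc_k$ and $\eta$.

\begin{pro}\label{jacquet}
We have
\begin{equation}\label{rec}
r_\n L(Y)=\sum_{k\ge0}\sum_p(-1)^p\,{\textstyle\bigwedge^p}\n\otimes L^0(\Pc_k\otimes Y)+L^{00}\big(\eta\,\delta'^{-1}\otimes r_{\n'}Y\big),
\end{equation}
in the sense that the components of any given generalized $\aa$-weight agree in the Grothendieck group of $\wt\M$. In the last term $a\in\GL(\E)$ acts through $(a,a')$. That term is omitted if $\V'$ is anisotropic.
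\end{pro}

This is clear if $\V'=0$, so let $\V'\ne0$. In the smooth model one would use the functions which vanish to infinite order at $x=0$, as in \cite{GX}. The space $\Gc$ contains no such functions, but a substitute appears after a localization.

Let $s$ be the element of $\aa$ which is the identity on $\E$, minus the constant $\frac12\dim_\R\X$. It acts on $\Gc$ as the Euler operator. For $\nu\in\C$ let $\mathcal O_\nu$ be the ring of germs at $\nu$ of holomorphic functions of $s$. The functor $Z\mapsto Z_\nu=\mathcal O_\nu\otimes_{\C[s]}Z$ is exact, and on a locally finite module it picks out the generalized $\nu$-eigenspace. Let $\mathcal J_\nu$ be the $\mathcal O_\nu$-span of the functions $p(x)|x|^{s-k}$, $p\in\Pc_k$. By restriction to the unit sphere $\Sigma\subseteq\X$ we have $\mathcal J_\nu=\mathcal O_\nu\otimes\C[\Sigma]$.

\begin{lem}\label{mellin}
There are exact sequences
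\begin{equation}\label{ses}
0\to\mathcal J_\nu\to\Gc_\nu\to\Pc_\nu\to0,
\end{equation}
compatible with $\mathfrak{gl}(\X)$, with $\wt\K_\E\times\wt\K'$, and with the multiplication by homogeneous polynomials, which shifts $\nu$.
\end{lem}

\begin{proof}
The Mellin transform
\[
\mathcal M\varphi(s,x)=\int_0^\infty\varphi(tx)\,t^{-s}\,\frac{dt}t
\]
is homogeneous of degree $s$ in $x$ and meromorphic in $s$, and it turns the Euler operator into the multiplication by $s$. Its poles are simple, and its residue at $\nu$ is minus the Taylor component $\varphi_\nu\in\Pc_\nu$.

The $\C[s]$-module $\Gc$ is free on the functions $p(x)e^{-|x|^2}$, where $p$ runs over a basis of the homogeneous harmonic polynomials. If $p$ has degree $l$, the transform of this function is $\frac12\Gamma(\frac{l-s}2)\,p(x)|x|^{s-l}$. The gamma function has no zeros. Hence $\mathcal M$ is injective on $\Gc_\nu$ and identifies the kernel of the residue map with $\mathcal J_\nu$. The compatibilities are clear from the integral.
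\end{proof}

Let $(\bigwedge\n)_j$ be the part of $\bigwedge\n$ of $\aa$-weight $j$. Lemma \ref{mellin} gives an exact sequence of complexes
\begin{equation}\label{sesc}
0\to\mathcal K\to({\textstyle\bigwedge}\n\otimes\F)_\nu\to\bigoplus_j({\textstyle\bigwedge}\n)_j\otimes\Pc_{\nu-j}\otimes\F_0\to0,
\end{equation}
where $\mathcal K=\mathcal O_\nu\otimes\bigwedge\n\otimes\C[\Sigma]\otimes\F_0$. Let $\mathcal R_\nu=\mathcal O_\nu\otimes\C[\K_\E]$ be the space of restrictions of the elements of $\mathcal J_\nu$ to $x_0\GL(\E)$. The groups $\GL(\E)$ and $\GL(\E')$ act on it by right and left translations. Induction is unnormalized and $\K'$-finite.

\begin{lem}\label{sphere}
If $\V'$ is anisotropic, then $\mathcal K$ is exact. Otherwise its only homology is
\[
H_0(\mathcal K)=\Ind_{\Pg'}^{\G'}(\mathcal R_\nu\otimes\eta\otimes\F_{00}).
\]
\end{lem}

\begin{proof}
Consider the equations $|x|^2=1$ and $x^*x=0$ in the complexification of $\X$. If $\G'$ is symplectic, the second is vacuous and they define a complexified sphere. For $\Og_{p,q}$, $\Ug_{p,q}$ and $\Sp_{p,q}$ they say $|x_+|^2=|x_-|^2=\frac12$ and define a product of two complexified spheres. For $\Og_m(\C)$ and $\Og^*_{2m}$ they define the complexified Stiefel manifold of orthonormal pairs in $\R^m$ and $\C^m$ respectively.

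In every case the equations prescribe non-degenerate Gram matrices. So their differentials are independent along the set $\Sigma_0$ of solutions, and $\K'_\C$ is transitive on $\Sigma_0$ by Witt's theorem. The set $\Sigma_0$ is empty if $\V'$ is anisotropic. Otherwise it is the complexification of $\K'x_0=\K'/\K'_0$.

It follows that the $\z$-homology of $\C[\Sigma]\otimes\F_0$ is $\C[\Sigma_0]\otimes\F_0=\Ind_{\K'_0}^{\K'}\F_0$, in degree zero. The complex computing the $\n/\z$-homology of this space is induced from its fiber at $x_0$. There $\n/\z$ acts through the isotropic subspace $\Hom(\V_0,\E')\subseteq\W_0$. In the mixed model of $\F_0$, on the functions on $\Hom(\V_0,\E'^*)$, this subspace acts by multiplication by the linear coordinates. So the homology of the fiber is $\F_{00}$, in degree zero, and the projection onto it is the evaluation at $0$.

The restriction to $x_0\GL(\E)$ followed by this evaluation is equivariant for $(\mathfrak m,\wt\K\cap\wt\M)$ and for $(\p',\wt\K'\cap\wt\Pg')$, by \eqref{mixed}; here $\n'$ acts by zero on the target. Frobenius reciprocity gives a homomorphism from $H_0(\mathcal K)$ to the induced module, and we have just seen that it is bijective.
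\end{proof}

We need Shapiro's lemma in the form
\begin{equation}\label{shapiro}
H_\bullet(\g',\K';\Ind_{\Pg'}^{\G'}(\sigma)\otimes Y)=H_\bullet(\p',\K'\cap\Pg';\delta'^{-1}\otimes\sigma\otimes Y).
\end{equation}
It holds at the level of the standard complexes. Indeed, $\g'/\kk'=\p'/(\kk'\cap\p')$, so the evaluation at the identity identifies the two cochain complexes, as in \cite[III.2.5]{BW}. Poincar\'e duality converts these into the chain complexes and produces the factor $\delta'^{-1}$.

\begin{proof}[Proof of Proposition \ref{jacquet}]
Tensor \eqref{sesc} with $Y$, apply the standard $(\g',\K')$-complex, and take the Euler characteristics of the three total complexes. For the middle one we compute the $(\g',\K')$-homology first and obtain $(r_\n L(Y))_\nu$. The same procedure for the right one gives the $\nu$-component of the double sum in \eqref{rec}.

For the left one we use Lemma \ref{sphere}, then \eqref{shapiro}, and then the Hochschild--Serre spectral sequences for $\n'$ and for $\GL(\E')$. Put $Z=\eta\delta'^{-1}\otimes\F_{00}\otimes H_p(\n',Y)$. By the Peter--Weyl theorem for $\K_\E$ and the flatness of $\mathcal O_\nu$, the $(\mathfrak{gl}(\E'),\K_{\E'})$-homology of $\mathcal R_\nu\otimes Z$ is $Z_\nu$, in degree zero, with $a$ acting through $(a,a')$. Taking the $(\g'_0,\K'_0)$-homology we obtain the $\nu$-component of the last term of \eqref{rec}. The modules that result have finite length by Proposition \ref{elliptic}, so the Euler characteristics are defined and additive.
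\end{proof}

\section{\bf The equality $\Theta_{L(Y)}=\Lambda_Y$.}

\begin{thm}\label{formula}
For every irreducible dual pair of type I and every genuine Harish-Chandra module $Y$ of $\wt\G'$ we have $\Theta_{L(Y)}=\Lambda_Y$ on $\wt\G''$.
\end{thm}

\begin{proof}
\emph{Suppose first that all the $\E_i$ are lines.} We argue by induction on $\dim\V$. If $I=\emptyset$, we are done by Proposition \ref{elliptic}. Otherwise let $\E=\E_1$ have the smallest $r_i$, and write $g=ag_0\in\GL(\E)\times\G_0$. Put $d=\det(1-\Ad g)_\n$. By \eqref{osborne}, $d\,\Theta_{L(Y)}(\t g)$ is the character of the left hand side of \eqref{rec}. We compare the two parts of the right hand side with the terms of \eqref{Lambda}.

Let $1\notin S$. The eigenvalues of $\gamma^{-1}:x\mapsto h^{-1}xa$ on $\X$ have moduli less than one and independent of $t$. By \eqref{flat},
\[
\Theta^\flat_q(\t g\t h)=\sum_{k\ge0}\tr(\t a\t h\mid\Pc_k)\ \Theta^\flat_{0,q}(\t g_0\t h),
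\]
where the last factor refers to $\W_0$. The series of traces converges geometrically, with all its derivatives in $t$. By Lemma \ref{cauchy} and the inductive hypothesis, the sum of the terms of \eqref{Lambda} with $1\notin S$ is the absolutely convergent series $\sum_k\Theta_{L^0(\Pc_k\otimes Y)}(\t g)$. Multiplied by $d$, this is the character of the double sum in \eqref{rec}.

Let $1\in S$. Write $h=a'h_0$ and $d'=\det(1-\Ad h)_{\n'}$. We have
\[
\U_0=\Hom(\V_0,\E'^*)\oplus\Hom(\E,\V'_0)\oplus\Hom(\E,\E'^*)\oplus\Hom(\E,\E').
\]
On these four summands $\gamma^{-1}$ has the same eigenvalues as the adjoint action has on
\[
\n/\z,\qquad \n'/\z',\qquad \z\oplus\z',\qquad \mathfrak{gl}(\E)
\]
respectively. For the third, split $\Hom(\E,\E'^*)\cong\D$ into its hermitian and skew-hermitian parts. Hence, with $D_\E$ and $D'_0$ the functions $D$ of $\GL(\E)$ and $\G'_0$,
\begin{align*}
|\det(1-\gamma^{-1})_{\U_0/\U_0^\gamma}|&=d\,d'\,|D_\E(a)|,\\
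|D'(h)|&=d'^2\,\delta'(h)^{-1}\,|D_\E(a)|\,|D'_0(h_0)|.
\end{align*}
Since $r_1$ is the smallest modulus, \eqref{osborne} applies to $Y$ at $h$. Therefore
\[
d\;\Theta_q^\flat(\t g\t h)\,\Theta_Y(\t h)\,|D'(h)|
=\Theta^\flat_{00,q}(\t g_0\t h_0)\,\eta(\t g\t h)\,\delta'(h)^{-1}\,\Theta_{r_{\n'}Y}(\t h)\,|D'_0(h_0)|.
\]
By the inductive hypothesis for $(\G_0,\G'_0)$, the sum of the terms with $1\in S$, multiplied by $d$, is the character of the last term of \eqref{rec}. This proves the equality at $\t g$.

\emph{Now let $\D=\R$ and argue by induction on the number of planes among the $\E_i$.} The tool is Harish-Chandra's matching condition for $\GL_2(\R)$. Let $\E$ be one of the planes, with modulus $r$, and write $g=bg_0$ with $b\in\GL(\E)$. We fix $\t g_0$ and vary $b$, lifted so that $\epsilon=1$. Choose an open interval around $\log r$ whose closure contains neither $0$ nor any other $\log r_i$. Let $\Omega\subseteq\C^2$ consist of the $(u_1,u_2)$ with both real parts in that interval. We let $b$ have the eigenvalues $e^{u_1}$, $e^{u_2}$, where $(u_1,u_2)\in\Omega$ and either $u_1<u_2$ are real ($b$ is split), or $u_2=\bar u_1$ and $0<\operatorname{Im}u_1<\pi$ ($b$ is non-split).

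Say that a function $f(b)$ \emph{matches} if for some holomorphic $\Phi$ on $\Omega$
\[
f(b)=\frac{\Phi(u_1,u_2)}{e^{u_1}-e^{u_2}}\ \ (b\text{ split}),\qquad
f(b)=\frac{\Phi(u_1,u_2)-\Phi(u_2,u_1)}{2(e^{u_1}-e^{u_2})}\ \ (b\text{ non-split}).
\]
Such functions form a module over the symmetric holomorphic functions on $\Omega$, and it contains the constants. A matching function which vanishes at the split elements is zero. At the split elements the theorem holds by induction. So it suffices to show that both of its sides match.

The characters of $\GL_2(\R)$ match. Indeed, they are spanned by the characters of the principal series, for which $\Phi$ is symmetric, and by the finite dimensional ones, for which $\Phi$ is antisymmetric. Apply \eqref{osborne} to the flag formed from all the $\E_i$. The determinant in it is symmetric, holomorphic and nowhere zero on $\Omega$. Hence $\Theta_{L(Y)}(\t b\t g_0)$ matches.

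In \eqref{Lambda} the element $\gamma_c$ does not depend on $b$. By Lemma \ref{cauchy} it is enough to check that the rest of the integrand matches, with $\Phi$ smooth in $t$. Apart from the factors singled out below, the factors of $\Theta^\flat(\t\gamma_\U)|D'(h)|$ which depend on $b$ are exponentials, or are of the form $|\det(1-\cdot)|^{\pm1}$ on real spaces where no eigenvalue has modulus one. These determinants have constant sign, so all such factors extend holomorphically to $\Omega$. There are three kinds of terms.

(i) If $\E_S\cap\E=0$, the rest of the integrand is symmetric and holomorphic.

(ii) If $\E\subseteq\E_S$, the maps from $\E$ to its image in $\V'$ contribute to $\Theta^\flat$ the factor $|D_\E(b)|^{-1}$. It cancels the factor $|D_\E(b)|$ of $|D'(h)|$. The other factors are symmetric, and $\Theta_Y(\t h)$ matches by \eqref{osborne}.

(iii) For split $b$ there are also pairs of terms in which $\E_S$ contains exactly one of the two eigenlines of $b$. The maps from the other eigenline to the image of this one contribute the factor $|e^{u_1}-e^{u_2}|^{-1}$. The remaining factors are holomorphic, including $\Theta_Y(\t h)$, by \eqref{osborne}. The two terms of a pair are interchanged by $u_1\leftrightarrow u_2$. So their sum has a symmetric $\Phi$, and it matches when extended by zero to the non-split elements.

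Thus $\Lambda_Y(\t b\t g_0)$ matches, and the proof is complete.
\end{proof}

For example, let $(\G,\G')=(\Sp_2(\R),\Og_{1,1})$, let $g$ have the eigenvalue $0<a<1$, and use the lifts with $\epsilon=1$. Let $Y$ be the trivial character or the determinant. The term $S=I$ is $a/(1-a^2)$. The term $S=\emptyset$ comes entirely from $\G'\setminus\G'_1$ and equals $\pm a/(1-a^2)$. So $L(Y)$ has the character value of a principal series in the first case, and the value zero in the second.

\section{\bf The equality $\Theta'_{\Pi'}=\Lambda_{\Pi'^c}$.}\label{chc}

We recall the construction of \cite[section 2]{P1}. Let $h\in\G'$ be generic, with the decomposition $\V'=\V'_e\oplus\bigoplus_j(\E'_j\oplus\E'^*_j)$. Let $\Hg'=\T'\times\prod_jF_j^\times$ be its centralizer and $\A'$ the vector part of $\Hg'$. Put $\W'=\Hom(\V,\V'_e)$ and $\X_j=\Hom(\V,\E'_j)$. The centralizer of $\A'$ in $\Sp(\W)$ is $\A''=\Sp(\W')\times\prod_j\GL_\R(\X_j)$.

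Przebinda integrates the Weyl symbol of $\omega$ over $\Hg'\backslash\W$ and obtains a distribution on $\wt\A''$. We multiply it by the value of the character of $\omega$ at a lift of $-1$, and translate it by that lift. As in \cite[section 6]{P2}, the integration over $\X_j^*$ then turns the symbol into the diagonal of the Schwartz kernel. The result is
\[
\kappa=\frac1{\vol(\Hg'/\A')}\ \Theta_{\W'}\otimes\bigotimes_j\kappa_j,
\]
where $\Theta_{\W'}$ is the distribution character of the Weil representation of $\W'$ and
\[
\kappa_j(\t m)=\epsilon(\t m)\,|\det m|^{-1/2}\int_{\R_{>0}\backslash(\X_j\setminus0)}\delta(m^{-1}x-x)\,d\dot x .
\]
By \cite[Lemma 2.9]{P1}, a covector in the wave front set of $\kappa$ at $\t\gamma$ has the form $z\mapsto\langle zw,w\rangle$, up to a fixed sign, where $\gamma w=w$. Let $\kappa_{\t h}$ be the pullback of $\kappa$ under $\t g\mapsto\t g\t h$, in the sense of \cite[Theorem 8.2.4]{Hormander}. Set
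\begin{equation}\label{defchc}
\Theta'_{\Pi'}(\Psi)=\int\Theta_{\Pi'}(\t h^{-1})\,|D'(h)|\,\kappa_{\t h}(\Psi)\,dh,
\end{equation}
the integral being over all generic classes of $\G'$. Under \eqref{hyp} this is the Cauchy Harish-Chandra integral as written in \cite[section 6]{P2}, after the substitution $h\mapsto-h$ and up to an overall constant, which we fix by \eqref{defchc}. In general \eqref{defchc} also involves the classes in $\G'\setminus\G'_1$.

\begin{pro}\label{chcpro}
The pullback $\kappa_{\t h}$ exists on $\wt\G''$. For $\Psi\in C_c^\infty(\wt\G'')$ the integral \eqref{defchc} converges absolutely and equals $\int\Psi\,\Lambda_{\Pi'^c}$.
\end{pro}

\begin{proof}
Let $g\in\G''$ have the centralizer $\Hg$, and put $\gamma=gh$. The fixed space $\X_j^\gamma$ is zero unless $h|_{\E'_j}$ is equivalent to some $g|_{\E_i}$. In that case it is a line over $F_j\cong F_i$, dual to the fixed space in $\X_j^*$. Different $j$ correspond to different $i$.

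The fixed space in $\W'$ is a sum of real planes, one for each circle factor of $\T$ which shares an eigenvalue with $h$. (The eigenvalues $\pm1$ are never shared.) That circle rotates its own plane and fixes the others. It follows that a non-zero covector in the wave front set of $\kappa$ has a non-zero restriction to $\h$. Hence the pullbacks to $\wt\G''$ and to $\wt\Hg\cap\wt\G''$ exist. The first is conjugation invariant, so it is determined by the second. We may therefore work with a test function $\psi$ supported in a small neighborhood of $\t g$ in $\wt\Hg$.

Suppose $\X_j^\gamma\ne0$, and identify $\E_i$ with $\E'_j$ and $F_i$ with $F_j$. The integral of the delta function over the $\gamma$-stable complement of the line $\X_j^\gamma$ gives the denominator in \eqref{flat}. On the line itself, $\int_{F_j^\times\backslash(F_j\setminus0)}\delta(u^{-1}x-x)\,d\dot x$ is the Dirac measure at $u=1$ relative to the Haar measure of $F_j^\times$. So the pullback of $\kappa_j/\vol(F_j^\times/\R_{>0})$ is $\Theta^\flat(\t\gamma|_{\X_j})$ times the Dirac measure of the condition $g|_{\E_i}=h|_{\E'_j}$.

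Next, the pullback of $\Theta_{\W'}$ is the limit of the functions $\tr(q^{\mathsf d}\omega(\t\gamma))$, formed for $\W'$. To see this, note that up to a scalar $e^{i\vartheta\mathsf d}$ is the action of the one-parameter group generated by $J$. Since $\langle Jw,w\rangle>0$, the expression $v(\vartheta)=\int\psi(\t g)\tr(e^{i\vartheta\mathsf d}\omega(\t\gamma))\,d\t g$ defines a distribution on the circle. By the transversality just verified, $v$ is smooth near $0$, and $v(0)$ is the value of the pullback on $\psi$. The Poisson integral of $v$ is $\int\psi(\t g)\tr(q^{\mathsf d}\omega(\t\gamma))\,d\t g$, and it converges to $v(0)$. On the summand $\Hom(\E_I\oplus\E_I^*,\V'_e)$ of $\W'$ the element $\gamma$ has no fixed vectors, so the corresponding factor of the trace converges smoothly to $\Theta^\flat$.

Now integrate over the classes $h$. The Dirac measures confine them to the classes $g_St$, and \eqref{defchc} becomes
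\[
\sum_S\int_{\Ell(\G'_S)}\lim_{q\uparrow1}\int_{\wt\Hg}\psi(\t g)\,\Theta_q^\flat(\t g\t h)\,\Theta_{\Pi'^c}(\t h)\,|D'(h)|\,d\t g\,dt\qquad(h=g_St).
\]
The local boundedness of $|D'|^{1/2}\Theta_{\Pi'^c}$ gives $|\Theta_{\Pi'^c}(\t h)D'(h)|\le C|D'_S(t)|^{1/2}$. Integrating over $g_e$ first and using Lemma \ref{cauchy}(c), we obtain a bound independent of $q$, of $t$ and of the other coordinates of $g$. This proves the absolute convergence and allows us to move the limit outside. Fubini's theorem and Lemma \ref{cauchy}(a),(b) then give $\int\psi\,\Lambda_{\Pi'^c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equality on $\wt\G''$ follows from Theorem \ref{formula} and Proposition \ref{chcpro}. Under \eqref{hyp}, $\Theta'_{\Pi'}$ is an invariant eigendistribution on $\wt\G_1$ by \cite[Theorem 4]{BP}, and hence a locally integrable function by \cite{HC}. So is the right hand side of \eqref{maineq}, and the two agree almost everywhere.
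\end{proof}

\section{\bf The algebraic and the smooth lifts.}

In this section we prove Theorem \ref{smooth}. The reduction to induced representations and the induction follow the pattern of \cite{GX}; the comparison itself comes from Lemma \ref{mellin}. In order to use the notation of section \ref{nhom}, we interchange the two groups. Thus $Z$ is a Harish-Chandra module of $\wt\G$, and $Q(Z)$ is the cone of the map from the standard $(\g,\K)$-complex of $\F\otimes Z$ to the $\wt\K'$-finite part of the standard complex of $\omega^\infty\hot Z^\infty$. We show that $Q(Z)$ is exact, by induction on $\dim\V$.

If $\G$ is compact, then the $\wt\K\times\wt\K'$-isotypic components of $\F$ are finite dimensional by \eqref{fft}, so the two complexes coincide. They also coincide if $\V'=0$. So assume that $\V$ is isotropic and $\V'\ne0$.

The functor $Q$ is exact. This follows from the Casselman--Wallach theorem \cite[chapter 11]{Wallach} and the exactness of $\hot$ on nuclear Fr\'echet spaces. By Casselman's theorem \cite[3.8]{Wallach}, an irreducible $Z$ fits into an exact sequence $0\to Z_1\to\Ind_\Pg^\G\sigma\to Z\to0$ with $\sigma$ irreducible. If $Q(\Ind\sigma)$ is exact, then $H_i(Q(Z))=H_{i-1}(Q(Z_1))$. By induction on $i$, and on the length, it therefore suffices to treat $Z=\Ind\sigma$.

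The proof of \eqref{shapiro} applies to both complexes. It replaces them by the $(\p,\K\cap\Pg)$-complexes of $\F\otimes\delta^{-1}\sigma$ and $\omega^\infty\hot\delta^{-1}\sigma^\infty$, where $\delta=|\det\Ad_\n|$. Take the $\aa$-homology first. Since $\aa$ acts on $\sigma$ by a scalar, we need the kernels and cokernels of the operators $s-\nu$ on $\Gc$ and on $\Ss(\X)$. The kernels are zero. We claim that there is a commutative diagram with exact rows
\[
\begin{array}{ccccccccc}
0&\to&\C[\Sigma]/\Pc_\nu&\to&\Gc/(s-\nu)\Gc&\to&\Pc_\nu&\to&0\\
&&\downarrow&&\downarrow&&\|\\
0&\to&C^\infty(\Sigma)/\Pc_\nu&\to&\Ss(\X)/(s-\nu)\Ss(\X)&\to&\Pc_\nu&\to&0.
\end{array}
\]
The maps on the right are $\varphi\mapsto\varphi_\nu$. Their kernels are identified by $\varphi\mapsto\mathcal M\varphi(\nu)$ with spaces of homogeneous functions of degree $\nu$ modulo $\Pc_\nu$. This is well defined because $\mathcal M((s-\nu)\varphi)(\nu)=-\varphi_\nu$.

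The first row follows from \eqref{ses}. In the second, every smooth homogeneous function is the transform of a function supported near $\Sigma$. Suppose $\varphi_\nu=0$ and $\mathcal M\varphi(\nu)\in\Pc_\nu$. By Borel's lemma we may change $\varphi$ by an element of $(s-\nu)\Ss(\X)$ so that it vanishes to infinite order at $0$ and $\mathcal M\varphi(\nu)=0$. Then
\[
\int_0^1\varphi(tx)\,t^{-\nu}\,\frac{dt}t=-\int_1^\infty\varphi(tx)\,t^{-\nu}\,\frac{dt}t
\]
is a Schwartz function which $s-\nu$ maps to $\varphi$. This proves the claim. It also shows that $s-\nu$ has a closed range.

The diagram has the compatibilities listed in Lemma \ref{mellin}. So it remains to compare the complexes formed with the $\Pc_\nu$, and those formed with $\C[\Sigma]\subseteq C^\infty(\Sigma)$.

For the former, filter by the degree in $\bigwedge\n$, and apply the inductive hypothesis to the pair $(\G_0,\G')$ and the modules $\bigwedge^p\n\otimes\sigma$.

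For the latter, take the $\n$-homology. The proof of Lemma \ref{sphere} works for smooth and Schwartz functions, since the Koszul complex of a set of coordinate functions resolves the restriction to their zero set, by Hadamard's lemma. So the two homologies sit in degree zero, and they are induced from $\K'_0$ to $\K'$ by $\F_{00}$ and by $\omega_{00}^\infty$ respectively. A $\wt\K'$-isotypic component of either involves only finitely many $\wt\K'_0$-isotypic components of the inducing space. Hence the inductive hypothesis for $(\G_0,\G'_0)$ applies. This proves that $Q(Z)$ is exact.

Finally, the smooth big theta lift is the largest Hausdorff quotient of the homology in degree zero. The isotypic components of that homology are finite dimensional. So in each isotypic component of the complex the boundaries have finite codimension, and are closed by the open mapping theorem. Thus passing to the Hausdorff quotient does not change the isotypic components. \qed

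\section{\bf The character of the big theta lift.}

In this section we prove Theorem \ref{conj}. We use the modules $\mathcal T_i$ from the proof of Proposition \ref{elliptic}.

The common zero set of $\mu'(\s')$ in $\W$ is a product of at most two varieties of the following kinds. In each case we list the codimension of the stratum on which the matrix $x$ has rank $k$.
\begin{enumerate}
\item Pairs $(x,y)\in M_{p,n}\times M_{q,n}$ with $xy^t=0$. The codimension is $(p-k)(n-k)+qk$. It is at least $pq$ for all $k$ if $n\ge p+q-1$.
\item Matrices $x\in M_{n,m}$ whose image is isotropic for a non-degenerate symmetric form. The codimension is $(m-k)(n-k)+\binom{k+1}2$. It is at least $\binom{m+1}2$ for all $k$ if $n\ge2m-1$.
\item The same for a symplectic form. The codimension is $(m-k)(n-k)+\binom k2$. It is at least $\binom m2$ for all $k$ if $n\ge2m-2$.
\end{enumerate}
They occur as follows.
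\[
\begin{array}{l|c|l}
(\G,\G')&\text{kind}&\text{parameters }(p,q,n)\text{ or }(m,n)\\ \hline
(\Sp_{2n}(\R),\Og_{p,q})&1&(p,q,n)\\
(\Ug_{r,s},\Ug_{p,q})&1&(p,q,r)\text{ and }(p,q,s)\\
(\Og^*_{2n},\Sp_{p,q})&1&(2p,2q,n)\\
(\Og_{r,s},\Sp_{2m}(\R))&2&(m,r)\text{ and }(m,s)\\
(\Og_n(\C),\Sp_{2m}(\C))&2&(2m,n)\\
(\Sp_{r,s},\Og^*_{2m})&3&(m,2r)\text{ and }(m,2s)\\
(\Sp_{2n}(\C),\Og_m(\C))&3&(m,2n)
\end{array}
\]
Under the hypothesis of (a) the zero set therefore has codimension $\dim\s'$. So a basis of $\s'$ maps to a homogeneous regular sequence, and $\C[\W]$ is free over $S(\s')$. The Koszul homology defining $\mathcal T_i$ is a Tor group over $S(\s')$ with $\C[\W]$ as one argument. Hence $\mathcal T_i=0$, and so $\Pi_{(i)}=0$, for $i>0$. Now (a) follows from Theorem \ref{main}.

For (b), let $A$ and $B$ be the standard representations of the factors of $\K'=\Ug_2\times\Ug_1$, and let $C$ and $\ell$ be those of $\K=\Ug_2\times\Ug_1$. Up to a passage to contragredients,
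\[
\C[\W]=S(C\otimes A\oplus C^*\otimes B^*)\otimes S(\ell^*\otimes A^*\oplus\ell\otimes B).
\]
The two summands of $\s'=A\otimes B^*\oplus A^*\otimes B$ map into the first and the second factor respectively. On $\wt\K'$ we have $\varsigma^2=\det A\otimes B^{-1}$. Let $Y=\Pi'^c$ be the genuine character $\det^{-1/2}$ of $\wt\G'$, so that $\varsigma\otimes Y=B^{-1}$ on $\K'$. Since $\s'$ acts by zero on $\gr Y$, the Koszul complex is a tensor product of two complexes, twisted by $B^{-1}$.

The first is of kind (1) with the parameters $(2,1,2)$. So its only homology is the quotient $\mathcal H$ of the first factor by the ideal generated by $A\otimes B^*$. This quotient is bigraded. Its parts of bidegrees $(j,0)$ and $(0,j)$ are $S^j(C\otimes A)$ and $S^j(C^*)\otimes B^{-j}$.

The second is the Koszul complex of $u_1v$ and $u_2v$ on $\C[u_1,u_2,v]$, where the $u_j$ span $\ell^*\otimes A^*$ and $v$ spans $\ell\otimes B$. If $e_1$, $e_2$ are its generators, then its homology is
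\[
H_0=\C[u_1,u_2]\oplus v\,\C[v],\qquad H_1=\C[u_1,u_2]\,(u_2e_1-u_1e_2),\qquad H_2=0 .
\]
The generator of $H_1$ transforms by $\ell^{-1}\otimes\det A^*\otimes B$.

We take the $\K'$-invariants in $\mathcal H\otimes H_i\otimes B^{-1}$. The summand $\C[u_1,u_2]$ of $H_0$ contributes nothing, because only negative powers of $B$ occur with it. The summand $v\,\C[v]$ pairs only with the bidegrees $(0,j)$, and $H_1$ only with the bidegrees $(j,0)$. By Cauchy's formula for $S(C\otimes A)$ we obtain, up to the twist by $\varsigma$,
\[
\mathcal T_0=\bigoplus_{j\ge0}S^j(C^*)\otimes\ell^{\,j+1},\qquad
\mathcal T_1=\bigoplus_{j\ge0}S^j(C)\otimes\det C\otimes\ell^{-j-1},
\]
and $\mathcal T_i=0$ for $i\ge2$. These two modules have no $\wt\K$-type in common, so the spectral sequence degenerates. Thus $\Pi_{(0)}$ and $\Pi_{(1)}$ are non-zero and have no common composition factor. By Theorem \ref{smooth}, $\Pi'$ occurs in the smooth correspondence too. By Theorem \ref{main},
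\[
\Theta'_{\Pi'}=\Theta_{\Pi_{(0)}}-\Theta_{\Pi_{(1)}} .
\]
Irreducible characters are linearly independent, and here they occur with both signs. So $\Theta'_{\Pi'}$ is not a multiple of the character of a representation. This proves (b). \qed

\begin{thebibliography}{Bou87}

\bibitem[APS17]{APS} J. Adams, D. Prasad and G. Savin, Euler--Poincar\'e characteristic for the oscillator representation, in \emph{Representation Theory, Number Theory, and Invariant Theory}, Progr. Math. 323, Birkh\"auser, 2017, 1--22.

\bibitem[BS17]{BS} Y. Bao and B. Sun, Coincidence of algebraic and smooth theta correspondences, \emph{Represent. Theory} 21 (2017), 458--466.

\bibitem[BP14]{BP} F. Bernon and T. Przebinda, The Cauchy Harish-Chandra integral and the invariant eigendistributions, \emph{Int. Math. Res. Not.} (2014), 3818--3862.

\bibitem[BW00]{BW} A. Borel and N. Wallach, \emph{Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups}, 2nd ed., Amer. Math. Soc., 2000.

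\bibitem[Bou87]{Bouaziz} A. Bouaziz, Sur les caract\`eres des groupes de Lie r\'eductifs non connexes, \emph{J. Funct. Anal.} 70 (1987), 1--79.

\bibitem[DP96]{DP} A. Daszkiewicz and T. Przebinda, The oscillator character formula, for isometry groups of split forms in deep stable range, \emph{Invent. Math.} 123 (1996), 349--376.

\bibitem[GX26]{GX} Z. Geng and H. Xue, Casselman--Wallach property for homological theta lifting, arXiv:2601.14832.

\bibitem[HC65]{HC} Harish-Chandra, Invariant eigendistributions on a semisimple Lie group, \emph{Trans. Amer. Math. Soc.} 119 (1965), 457--508.

\bibitem[HS83]{HS} H. Hecht and W. Schmid, Characters, asymptotics and $\n$-homology of Harish-Chandra modules, \emph{Acta Math.} 151 (1983), 49--151.

\bibitem[H\"or83]{Hormander} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem[How89]{Howe} R. Howe, Transcending classical invariant theory, \emph{J. Amer. Math. Soc.} 2 (1989), 535--552.

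\bibitem[Hua25]{Huang} C. Huang, On the twisted Osborne conjecture, arXiv:2510.09975.

\bibitem[Kit21]{Kitagawa} M. Kitagawa, Family of $\mathcal D$-modules and representations with a boundedness property, arXiv:2109.05556.

\bibitem[Kud86]{Kudla} S. Kudla, On the local theta-correspondence, \emph{Invent. Math.} 83 (1986), 229--255.

\bibitem[LM15]{LM} H. Y. Loke and J.-J. Ma, Invariants and $K$-spectrums of local theta lifts, \emph{Compos. Math.} 151 (2015), 179--206.

\bibitem[LP22]{LP} H. Y. Loke and T. Przebinda, The character correspondence in the stable range over a $p$-adic field, arXiv:2207.07298.

\bibitem[Mer21]{Merino} A. Merino, Transfer of characters for discrete series representations of the unitary groups in the equal rank case via the Cauchy--Harish-Chandra integral, arXiv:2101.02063.

\bibitem[Prz00]{P1} T. Przebinda, A Cauchy Harish-Chandra integral, for a real reductive dual pair, \emph{Invent. Math.} 141 (2000), 299--363.

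\bibitem[Prz18]{P2} T. Przebinda, The character and the wave front set correspondence in the stable range, \emph{J. Funct. Anal.} 274 (2018), 1284--1305; arXiv:1602.08401.

\bibitem[Wal]{Wallach} N. Wallach, \emph{Real Reductive Groups I, II}, Academic Press, 1988, 1992.

\end{thebibliography}
\end{document}
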